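\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{nicefrac}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bR}{\mathbb{R}}

\title{Matching Size sans Maximal Matching: The Optimal Ratio for\\ Bounded Arboricity Graphs in Polylogarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

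\begin{document}
\maketitle

\begin{abstract}
How well can the size of a maximum matching in a sparse graph be estimated using one pass over the edges and polylogarithmic space? For graphs of arboricity $\alpha$, the best approximation ratio known is $1/(\alpha+2)$, which is $\nicefrac{1}{5}$ for planar graphs, whereas the known impossibility results exclude only ratios above $\nicefrac{2}{3}$. We show that the answer for bounded arboricity graphs is $\nicefrac{1}{2}$. For all constants $\alpha$ and $\eps>0$, we give a $(\nicefrac{1}{2}-\eps)$-approximation algorithm that uses $O(\log^2 n)$ bits and works for every edge order. We also prove that, for every $\eps>0$, a $(\nicefrac{1}{2}+\eps)$-approximation requires $\Omega(\sqrt{n})$ bits already in bipartite graphs whose degrees are bounded by a constant depending on $\eps$.

Although $\nicefrac{1}{2}$ is the ratio of a maximal matching, our algorithm does not simulate one. It builds on an idea of Feldman and Szarf, who replaced the maximal matching by a greedy structure in which a vertex can be partially occupied. We show that a fractional rule of this kind retains the ratio $\nicefrac{1}{2}$, and that its value, unlike the individual decisions of the usual greedy algorithm, can be approximated by following a few sampled edges forward in the stream.
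\end{abstract}

\section{Introduction} \label{sec:introduction}

Maximum matching has been a central test case for graph algorithms in the data stream model since the work of Feigenbaum et al.~\cite{FKMSZ05}. An algorithm that outputs a matching needs space that is roughly linear in the number $n$ of vertices, and the power of a single pass in this regime is now understood. Greedily building a maximal matching gives a $\nicefrac{1}{2}$-approximation, and Assadi, Jiang and Xiang~\cite{AJX26b} recently proved that no better constant is possible.

When only the \emph{size} of a maximum matching is required, one can hope for polylogarithmic space. This is far too little for running the greedy algorithm, and the main positive results concern graphs of bounded arboricity, a family that includes the planar graphs, every other proper minor-closed class, and the graphs of bounded degree. Esfandiari et al.~\cite{EHLMO18} initiated this line of work with an $\Omega(1/\alpha)$-approximation for graphs of arboricity $\alpha$ in $\tilde{O}(\alpha n^{2/3})$ space. They also showed that a constant ratio above $\nicefrac{2}{3}$ requires $\Omega(\sqrt{n})$ bits, even for forests. Cormode et al.~\cite{CJMM17} were the first to obtain polylogarithmic space, and McGregor and Vorotnikova~\cite{MV18} achieved the ratio $1/(\alpha+2)-\eps$ using $O(\eps^{-2}\log n)$ words.

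To our knowledge, neither the ratio $1/(\alpha+2)$ nor the bound $\nicefrac{2}{3}$ has been improved since. In particular, it was not known whether the ratio must tend to zero as the arboricity grows, as it must in streams that allow deletions~\cite{AKL17}. We show that it need not, and we determine the best ratio that can be guaranteed for every constant arboricity. Table~\ref{tbl:results} compares our results with the earlier ones.

\begin{table}[ht]
\caption{Approximation ratios for estimating the maximum matching size in one pass over an adversarially ordered stream. The algorithms use polylogarithmic space for constant $\alpha$ and $\eps$, and the impossibility results apply to $o(\sqrt{n})$ space.} \label{tbl:results}
\begin{center}
\begin{tabular}{l|l|cr|cr}
\textbf{Result}&\textbf{Type of Graphs}&\multicolumn{2}{c|}{\textbf{State-of-the-Art}}&\multicolumn{2}{c}{\textbf{This Paper}}\\
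\hline
\rule{0pt}{2.8ex}Algorithm&Planar&$\frac{1}{5}-\eps$&\cite{MV18}&$\frac{1}{2}-\eps$&(\ref{thm:algorithm})\\[1mm]
Algorithm&Arboricity $\alpha$&$\frac{1}{\alpha+2}-\eps$&\cite{MV18}&$\frac{1}{2}-\eps$&(\ref{thm:algorithm})\\[1mm]
\hline
\rule{0pt}{2.8ex}Impossibility&Arboricity $O_\eps(1)$&$\frac{2}{3}+\eps$&\cite{EHLMO18}&$\frac{1}{2}+\eps$&(\ref{thm:hardness})
\end{tabular}
\end{center}
\end{table}

An algorithm with little memory can sample some edges and watch what arrives near them afterwards. It can therefore evaluate a greedy rule that scans the stream \emph{backwards}, provided that the decision about an edge depends only on short chains of later edges. The rule that builds a maximal matching does not have this property. If the edges of a long path arrive in order, then the decision about an edge depends on the parity of its distance from the end of the path.

Our way around this comes from the work of Feldman and Szarf~\cite{FS22} on two-pass and three-pass algorithms. Instead of a maximal matching, their first pass greedily grows a subgraph whose components have up to three vertices. A vertex that already has an edge can thus be partially occupied, and an edge is rejected only when its two end-points \emph{together} are too occupied. Accordingly, their analysis divides the blame for a rejected edge between its end-points, in amounts of $0$, $\nicefrac{1}{2}$ or $1$. We turn this blame into a continuous quantity, and let it drive the greedy process. Every vertex has a \emph{load}, initially zero. When an edge is scanned and the loads of its end-points sum to less than $1$, we raise the two loads equally until their sum is $1$, and the amount added to each is the weight of the edge. We call this the \emph{halving rule}. It has two useful properties.
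\begin{itemize}
\item It is as accurate as a maximal matching. The total weight of the edges is between one half of the maximum matching size and this size itself.
\item It forgets the distant parts of the graph. On the above path the weights are $\nicefrac{1}{2},\nicefrac{1}{4},\nicefrac{3}{8},\dotsc$, and they converge quickly to $\nicefrac{1}{3}$. In general, the weights solve a triangular system whose quadratic form is positive definite. Positive definiteness lets us approximate the solution in a few parallel rounds, and triangularity means that in these rounds every edge looks only at later edges.
\end{itemize}
These properties lead to the following theorem, which is proved in Section~\ref{sec:algorithm}.

\begin{restatable}{theorem}{ThmAlgorithm} \label{thm:algorithm}
For every integer $\alpha\geq 1$ and $\eps\in(0,\nicefrac{1}{2})$, there is a single-pass algorithm that, with probability at least $1-1/n$, outputs a $(\nicefrac{1}{2}-\eps)$-approximation of the maximum matching size in a graph of arboricity at most $\alpha$. The algorithm uses $2^{O(\eps^{-4}\log^2(\alpha/\eps))}\cdot\log^2 n$ bits of space.
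\end{restatable}

For constant $\eps$, the space is $O(\log^2 n)$ bits when $\alpha$ is a constant, and it remains $n^{o(1)}$ as long as $\alpha=2^{o(\sqrt{\log n})}$. The dependence on $\alpha$ and $\eps$ is, however, much worse than in~\cite{MV18}. Section~\ref{sec:hardness} shows that the ratio cannot be improved.

\begin{restatable}{theorem}{ThmHardness} \label{thm:hardness}
For every constant $\eps>0$ there is a constant $\Delta$ with the following property. Every single-pass algorithm that, with probability at least $\nicefrac{2}{3}$, outputs a $(\nicefrac{1}{2}+\eps)$-approximation of the maximum matching size in bipartite graphs of maximum degree at most $\Delta$ uses $\Omega(\sqrt{n})$ bits of space.
\end{restatable}

A graph of maximum degree $\Delta$ has arboricity at most $\Delta$. Hence, the best ratio achievable in polylogarithmic space is at least $\nicefrac{1}{2}$ (up to $\eps$) for every constant $\alpha$, and it tends to $\nicefrac{1}{2}$ as $\alpha$ grows. We do not determine this ratio for a particular small class. For planar graphs it is now known to lie between $\nicefrac{1}{2}$ and $\nicefrac{2}{3}$, as was previously known for forests~\cite{CJMM17,MV18}.

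Theorem~\ref{thm:hardness} does not follow from the result of~\cite{AJX26b}, which concerns finding a matching in graphs that are too dense to be stored. Nevertheless, its proof uses the combinatorial objects constructed in that paper, called blueprints, as a black box. Our contribution there is a reduction that turns a blueprint into a lower bound for estimation in bounded degree graphs.

\subsection{Related Work} \label{ssc:related_work}

The estimators of~\cite{CJMM17,MV18} count the edges that are followed by only a few other edges at each end-point. We use the same set of edges, with a larger threshold, and the same method of lowering the sampling rate when the sample becomes too large. That such a set nearly preserves the matching size when the threshold is large is an instance of a sparsifier due to Solomon~\cite{Solomon18}; we give a direct proof of the statement that we need. The halving rule can also be viewed as the local ratio step of Paz and Schwartzman~\cite{PS17} taken at half its size, and Lemma~\ref{lem:W_upper} is their stack unwinding argument. Conditions on the sum of the degrees of the two end-points of an edge go back to the edge degree constrained subgraphs of Bernstein and Stein~\cite{BS15}. Our parallel rounds are multiplicative updates, and their analysis follows the standard treatment of mirror descent for monotone operators (see, e.g.,~\cite{Nemirovski04}). Estimating a sum by simulating a local algorithm at sampled locations is an idea of Parnas and Ron~\cite{PR07}.

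Boolean hidden matching~\cite{GKKRW08,VY11} was first applied to matching size in~\cite{EHLMO18}, and its hypergraph version shows that a $(1-\eps)$-approximation requires $n^{1-O(\eps)}$ space~\cite{BGMMSVZ19}. The hybrid argument in Section~\ref{sec:hardness} is modeled on the one of Kapralov, Khanna and Sudan~\cite{KKS15} for maximum cut. Blueprints were introduced in~\cite{AJX26a}.

The problem has been studied in several other stream models. For planar graphs under vertex arrivals, Jowhari~\cite{Jowhari23} obtained the ratio $\nicefrac{2}{7}-\eps$ in $\tilde{O}(\sqrt{n})$ space. When the edges arrive in random order, polylogarithmic space suffices for a polylogarithmic approximation in general graphs~\cite{KKS14}, and local algorithms can be simulated in bounded degree graphs~\cite{MMPS17}. For streams with deletions, Assadi, Khanna and Li~\cite{AKL17} showed that a $(1/\alpha)$-approximation requires $\Omega(\sqrt{n}/\alpha^{2.5})$ bits in graphs of arboricity $O(\alpha)$, so Theorem~\ref{thm:algorithm} cannot be extended to such streams. See McGregor~\cite{McGregor26} for a recent polynomial space algorithm in that model.

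\section{Preliminaries}

The input is a simple graph $G=(V,E)$ on a known set of $n\geq 2$ vertices. Its edges $e_1,\dotsc,e_m$ arrive once each, in an arbitrary order that is fixed in advance. We write $\mu$ for the size of a maximum matching of $G$, and assume that $\mu\geq 1$. A number $\hat{\mu}$ is a \emph{$\rho$-approximation} if $\rho\mu\leq\hat{\mu}\leq\mu$. The arboricity of $G$ is the least number of forests whose union is $G$. The only fact about it that we use is that, if it is at most $\alpha$, then every set $U\subseteq V$ spans at most $\alpha|U|$ edges.

For a set $F\subseteq E$ and an edge $e\in F$, let $N^+_F(e)$ be the set of edges of $F$ that share an end-point with $e$ and arrive after $e$. A \emph{chain of length $j$ in $F$} is a sequence $f_0,\dotsc,f_j$ of edges of $F$ such that $f_i\in N^+_F(f_{i-1})$ for every $1 \leq i \leq j$. Given a real vector $x$ indexed by $F$, the \emph{load} of a vertex $v$ is $\ell_v(x)=\sum_{e\in F:v\in e}x_e$. We also define a linear operator $T_F$ by
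\[
(T_Fx)_e=2x_e+\sum_{f\in N^+_F(e)}x_f\enspace.
\]
If $x$ is non-negative, then every edge $e=(u,v)$ of $F$ satisfies
\begin{equation} \label{eq:T_load}
0\leq(T_Fx)_e\leq\ell_u(x)+\ell_v(x)\enspace.
\end{equation}

We use two forms of the Chernoff bound. If $\Sigma$ is a sum of independent random variables in $[0,1]$ and its mean is $\nu$, then $\Pr[|\Sigma-\nu|>\delta\nu]\leq 2\exp(-\delta^2\nu/3)$ for $\delta\in(0,1)$, and $\Pr[\Sigma>\tau]\leq\exp(-\tau/6)$ for $\tau\geq 2\nu$.

\section{Single-Pass Algorithm for Bounded Arboricity Graphs} \label{sec:algorithm}

This section is devoted to our algorithmic result, restated here.
\ThmAlgorithm*

The algorithm uses the parameters
\[
\delta=\frac{1}{\lceil 10/\eps\rceil}\leq\frac{1}{20},\qquad
D=\frac{4\alpha}{\delta^2},\qquad
\eta=\frac{\delta^2}{18},\qquad
r=\left\lceil\frac{36(4+\ln D)}{\delta^4}\right\rceil,\qquad
\tau=\left\lceil\frac{2400D\ln n}{\delta^2}\right\rceil.
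\]
Note that $D$ and $1/\eta$ are integers. An edge is \emph{alive} at time $t$ if it is one of $e_1,\dotsc,e_t$ and, at each of its end-points, fewer than $D$ of these edges arrive after it. Let $H_t$ be the set of edges alive at time $t$, and let $H=H_m$. An edge that stops being alive never becomes alive again. The \emph{cone} $\Gamma_t(e)$ of an edge $e\in H_t$ is the set of edges that can be reached from $e$ by a chain of length at most $r$ in $H_t$. In particular, it contains $e$.

The algorithm has two parts. Algorithm~\ref{alg:scores} is an offline procedure that assigns a \emph{score} to every edge of a set $F\subseteq H$. We will see that, for $F=H$, the sum of the scores is close to the total weight produced by the halving rule.

\begin{algorithm}[ht]
\caption{\textsc{Scores}$(F)$} \label{alg:scores}
Let $x^0_e\gets 1/D$ for every $e\in F$.\\
\For{$k=0$ \KwTo $r-1$}
{
Let $x^{k+1}_e\gets x^k_e\cdot\bigl(1+\eta(1-(T_Fx^k)_e)\bigr)$ for every $e\in F$.
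}
Let $\bar{x}\gets\frac{1}{r}\sum_{k=0}^{r-1}x^k$.\\
\Return{the scores $z^F_e=\bar{x}_e\cdot(T_F\bar{x})_e$ of the edges $e\in F$.}
\end{algorithm}

Algorithm~\ref{alg:stream} is the streaming algorithm itself. It maintains a random sample $R$ of the alive edges, which we call \emph{roots}, and the union $F$ of their cones. The edges of $F$ are kept in their order of arrival, and each has one counter per end-point. When the stream ends, the scores of the roots are used to estimate the sum of all the scores.

\begin{algorithm}[ht]
\caption{\textsc{Matching Size via the Halving Rule}} \label{alg:stream}
Let $R\gets\varnothing$, $F\gets\varnothing$ and $\lambda\gets 0$.\\
\For{every arriving edge $e_t$}
{
For every $f\in F$ that shares an end-point with $e_t$, increment the counter of $f$ at this end-point. If the counter reaches $D$, remove $f$ from $F$ and from $R$.\\
Add $e_t$ to $F$ with both counters set to $0$.\\
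Draw an independent level $h(e_t)\in\{0,\dotsc,\lceil\log_2 n\rceil\}$ such that $\Pr[h(e_t)\geq j]=2^{-j}$ for every $j$ in this range. If $h(e_t)\geq\lambda$, add $e_t$ to $R$.\\
\While{$|R|>\tau$}
{
Increment $\lambda$, and remove from $R$ the edges whose level is below $\lambda$.
}
Remove from $F$ every edge that cannot be reached from $R$ by a chain of length at most $r$ in $F$. \label{line:prune}
}
Compute the scores $z^F$ using Algorithm~\ref{alg:scores}.\\
\Return{$(1+\delta)^{-3}\cdot 2^\lambda\sum_{e\in R}z^F_e$.}
\end{algorithm}

We first verify that the algorithm stores the edges it is meant to store, and that it fits in the promised space.

\begin{observation} \label{obs:alive}
For every $t$, the maximum degree of $H_t$ is at most $D$, $|H_t|\leq 2D\mu$, and $|\Gamma_t(e)|\leq(2D)^r$ for every $e\in H_t$.
\end{observation}
\begin{proof}
The alive edges at a vertex are among the last $D$ edges to arrive at it. The end-points of a maximal matching of $G$ are at most $2\mu$ vertices that cover $H_t$, which gives the second claim. The third holds since $|N^+_{H_t}(f)|\leq 2D-2$ for every $f\in H_t$, and $\sum_{j=0}^r(2D-2)^j\leq(2D)^r$.
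\end{proof}

\begin{lemma} \label{lem:invariant}
After $e_t$ is processed, $R=\{e\in H_t\mid h(e)\geq\lambda\}$ and $F=\bigcup_{e\in R}\Gamma_t(e)$.
\end{lemma}
\begin{proof}
We use induction on $t$. An edge enters $F$ only upon its arrival, so the counters of the edges in $F$ are exact, and the edges removed because of a counter are precisely the edges of $F$ that stop being alive. Since $R\subseteq F$ and $\lambda$ never decreases, this proves the claim about $R$, and shows that $F\subseteq H_t$.

We claim that, just before Line~\ref{line:prune}, $F$ contains $\Gamma_t(e)$ for every $e\in R$. It contains $e_t$, so consider an edge $f\in\Gamma_t(e)$ other than $e_t$. All the edges on a chain from $e$ to $f$ in $H_t$ arrived before time $t$ and are alive at time $t$. Hence, they were alive at time $t-1$, and $e$ was a root at that time. By the induction hypothesis $f$ was in $F$ at time $t-1$, and it has not been removed because it is still alive. This proves the claim. It follows that the chains of length at most $r$ that start in $R$ are the same in $F$ and in $H_t$, and so Line~\ref{line:prune} leaves exactly the union of the cones.
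\end{proof}

\begin{lemma} \label{lem:bounded}
For every $F\subseteq H$ and $0\leq k\leq r$, the vector $x^k$ of Algorithm~\ref{alg:scores} is positive and all its loads are at most $2$. Consequently, $0\leq(T_Fx^k)_e\leq 4$ and $0\leq z^F_e\leq 8$ for every $e\in F$.
\end{lemma}
\begin{proof}
The loads of $x^0$ are at most $1$. Assume that $x=x^k$ is positive and has loads at most $2$. By Inequality~\eqref{eq:T_load}, every coordinate is multiplied in the next round by at least $1-3\eta>0$. Now fix a vertex $v$, and let $\ell=\ell_v(x)$. The sum $\sum_{e\ni v}x_e(T_Fx)_e$ includes the square of $x_e$ for every edge $e$ at $v$, and the product $x_ex_f$ for every unordered pair of edges at $v$. Its other terms are non-negative, so it is at least $\ell^2/2$. Therefore,
\[
\ell_v(x^{k+1})\leq(1+\eta)\ell-\frac{\eta\ell^2}{2}=\ell+\frac{\eta\ell}{2}(2-\ell)\leq 2\enspace.
\]
The loads of the average $\bar{x}$ are also at most $2$, and the remaining claims follow from Inequality~\eqref{eq:T_load}.
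\end{proof}

\begin{corollary} \label{cor:space}
Algorithm~\ref{alg:stream} uses $2^{O(\eps^{-4}\log^2(\alpha/\eps))}\cdot\log^2 n$ bits of space.
\end{corollary}
\begin{proof}
By Observation~\ref{obs:alive} and Lemma~\ref{lem:invariant}, the algorithm never stores more than $\tau(2D)^r+1$ edges. Each of them takes $O(\log n)$ bits, including its counters and level. Algorithm~\ref{alg:scores} can be executed in exact arithmetic: the coordinates of $x^k$ are integer multiples of $1/q_k$, where $q_0=D$ and $q_{k+1}=q_k^2/\eta$, and they are bounded by Lemma~\ref{lem:bounded}. Since $q_k/\eta=(D/\eta)^{2^k}$, this takes $O(2^r\log(D/\eta))$ bits per edge. The total is $D^{O(r)}\log^2 n$ bits.
\end{proof}

We turn to the approximation ratio. From now on, $T$ and $z_e$ stand for $T_H$ and $z^H_e$. The next observation shows that the algorithm computes the correct score of every root, although it holds only a small part of $H$.

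\begin{observation} \label{obs:local}
If $e\in H$ and $\Gamma_m(e)\subseteq F\subseteq H$, then $z^F_e=z_e$.
\end{observation}
\begin{proof}
Compare the executions of Algorithm~\ref{alg:scores} on $F$ and on $H$. We claim that they agree on $x^k_f$ whenever $f$ can be reached from $e$ by a chain of length at most $r-k$ in $H$. This is clear for $k=0$. If $f$ can be reached in at most $r-k-1$ steps, then the edges of $N^+_H(f)$ can be reached in at most $r-k$ steps. Thus, they belong to $F$, and both executions compute $x^{k+1}_f$ from the same values. By the claim, the executions agree on $\bar{x}$ at $e$ and at the edges of $N^+_H(e)=N^+_F(e)$, and these values determine the score of $e$.
\end{proof}

Algorithm~\ref{alg:halving} applies the halving rule to $H$, from the last edge to the first. It is never executed, and serves only as a reference point for the analysis.

\begin{algorithm}[ht]
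\caption{\textsc{The Halving Rule}} \label{alg:halving}
\For{every edge $e\in H$, in reverse order of arrival}
{
Let $x^*_e\gets\frac{1}{2}\max\bigl\{0,\;1-\sum_{f\in N^+_H(e)}x^*_f\bigr\}$.
}
\end{algorithm}

Let $W=\sum_{e\in H}x^*_e$ and $\ell^*_v=\ell_v(x^*)$, so that $\sum_{v}\ell^*_v=2W$. The definition of $x^*$ gives $0\leq x^*_e\leq\nicefrac{1}{2}$ and
\begin{equation} \label{eq:complementarity}
(Tx^*)_e\geq 1\text{ for every $e\in H$, with equality if $x^*_e>0$}\enspace.
\end{equation}
Together with Inequality~\eqref{eq:T_load}, this yields
\begin{equation} \label{eq:cover}
\ell^*_u+\ell^*_v\geq 1\text{ for every $(u,v)\in H$}\enspace.
\end{equation}
The next two lemmata show that $W$ is almost a $\nicefrac{1}{2}$-approximation of $\mu$.

\begin{lemma} \label{lem:W_upper}
$W\leq\mu$.
\end{lemma}
\begin{proof}
Scan the edges with $x^*_e>0$ in their order of arrival, and greedily build a matching $M$ out of them. Each scanned edge either belongs to $M$ or belongs to $N^+_H(e)$ for some $e\in M$. Hence, by~\eqref{eq:complementarity},
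\[
W\leq\sum_{e\in M}\Bigl(x^*_e+\sum_{f\in N^+_H(e)}x^*_f\Bigr)\leq\sum_{e\in M}(Tx^*)_e=|M|\leq\mu\enspace.\qedhere
\]
\end{proof}

\begin{lemma} \label{lem:W_lower}
$\mu\leq(2+6\delta)W$.
\end{lemma}
\begin{proof}
Call a vertex \emph{heavy} if its degree in $G$ exceeds $D$. Every edge outside $H$ has a heavy end-point. Let $S$ be the set of heavy vertices $v$ with $\ell^*_v<1-\delta$, and let $U$ be the set of all vertices $v$ with $\ell^*_v\geq\delta$. Then $|U|\leq 2W/\delta$, and every heavy vertex belongs to $S\cup U$.

We first show that $S$ is small. Let $v\in S$, and let $(v,u)$ be one of the last $D$ edges to arrive at $v$. If this edge is in $H$, then $u\in U$ by Inequality~\eqref{eq:cover}. Otherwise, at least $D$ edges arrive at $u$ after it, so $u$ is heavy. In both cases $u\in S\cup U$. Thus, $S\cup U$ spans at least $D|S|/2$ edges, and the bound on the arboricity gives $D|S|/2\leq\alpha(|S|+|U|)$. Since $\alpha\leq D/4$, we get
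\[
|S|\leq\frac{4\alpha|U|}{D}=\delta^2|U|\leq 2\delta W\enspace.
\]

Now consider an edge $(u,v)$ of $G$ that avoids $S$. It either belongs to $H$ or has a heavy end-point outside $S$, and in both cases $\ell^*_u+\ell^*_v\geq 1-\delta$. A matching has at most $2W/(1-\delta)$ such edges, and at most $|S|$ other edges. Therefore, $\mu\leq 2W/(1-\delta)+2\delta W\leq(2+6\delta)W$.
\end{proof}

Our next goal is to relate $W$ to the sum of the scores $Z=\sum_{e\in H}z_e$. The link between them is the quadratic form $\Phi(x)=\langle x,Tx\rangle$.

\begin{observation} \label{obs:form}
For every real vector $x$ indexed by $H$,
\[
\Phi(x)=\sum_{e\in H}x_e^2+\frac{1}{2}\sum_{v\in V}\ell_v(x)^2\enspace.
\]
In particular, $\sqrt{\Phi}$ is a norm. Moreover, $\Phi(x^*)=W$, and $\Phi(\bar{x})=Z$ for the vector $\bar{x}$ computed by Algorithm~\ref{alg:scores} on $H$.
\end{observation}
\begin{proof}
Both sides of the identity equal $2\sum_e x_e^2$ plus the sum of $x_ex_f$ over all unordered pairs of adjacent edges of $H$. The equality $\Phi(x^*)=W$ follows from~\eqref{eq:complementarity}, and $\Phi(\bar{x})=Z$ holds by the definition of the scores.
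\end{proof}

\begin{lemma} \label{lem:convergence}
When Algorithm~\ref{alg:scores} is executed on $H$, it computes a vector $\bar{x}$ with $\Phi(\bar{x}-x^*)\leq\delta^2W$.
\end{lemma}
\begin{proof}
For a positive vector $x$, define the potential
\[
\Psi(x)=\sum_{e\in H}\Bigl(x_e-x^*_e+x^*_e\ln\frac{x^*_e}{x_e}\Bigr)\enspace,
\]
where $0\ln 0=0$. Every term of this sum is non-negative. By Inequality~\eqref{eq:cover}, the vertices with $\ell^*_v\geq\nicefrac{1}{2}$ cover $H$. There are at most $4W$ of them, so $|H|\leq 4DW$. As $x^*_e\leq 1$, this implies
\[
\Psi(x^0)\leq|H|/D+W\ln D\leq(4+\ln D)W\enspace.
\]

Fix a round $k$, and let $g=\one-Tx^k$. By Lemma~\ref{lem:bounded}, $|g_e|\leq 3$ for every edge $e$. Using the inequality $\ln(1+y)\geq y-y^2$, which holds for $|y|\leq\nicefrac{1}{2}$, we get
\[
\Psi(x^{k+1})-\Psi(x^k)=\sum_{e\in H}\bigl(\eta x^k_eg_e-x^*_e\ln(1+\eta g_e)\bigr)\leq\eta\langle x^k-x^*,g\rangle+9\eta^2W\enspace.
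\]
Since $g=(\one-Tx^*)-T(x^k-x^*)$, we also have
\[
\langle x^k-x^*,g\rangle=\langle x^k,\one-Tx^*\rangle-\langle x^*,\one-Tx^*\rangle-\Phi(x^k-x^*)\leq-\Phi(x^k-x^*)\enspace,
\]
where the inequality holds because, by~\eqref{eq:complementarity}, the first inner product is non-positive and the second is zero. Summing over the $r$ rounds and using $\Psi(x^r)\geq 0$ gives
\[
\frac{1}{r}\sum_{k=0}^{r-1}\Phi(x^k-x^*)\leq\Bigl(\frac{4+\ln D}{\eta r}+9\eta\Bigr)W\leq\delta^2W\enspace.
\]
The left hand side is at least $\Phi(\bar{x}-x^*)$ because $\Phi$ is convex.
\end{proof}

Applying the triangle inequality for $\sqrt{\Phi}$ to Observation~\ref{obs:form} and Lemma~\ref{lem:convergence}, we obtain the first claim of the next corollary. The second then follows from Lemma~\ref{lem:W_lower} and $\delta\leq\nicefrac{1}{20}$.

\begin{corollary} \label{cor:Z}
$(1-\delta)^2W\leq Z\leq(1+\delta)^2W$, and $Z\geq\mu/3$.
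\end{corollary}

It remains to account for the sampling. Let $Z_j=2^j\sum_{e\in H:h(e)\geq j}z_e$. By Lemma~\ref{lem:invariant} and Observation~\ref{obs:local}, the output of Algorithm~\ref{alg:stream} is $Z_\lambda/(1+\delta)^3$ for the final value of $\lambda$.

\begin{lemma} \label{lem:sampling}
With probability at least $1-1/n$, the final value of $\lambda$ satisfies $|Z_\lambda-Z|\leq\delta Z$.
\end{lemma}
\begin{proof}
Let $\lambda^*$ be the smallest non-negative integer such that $4D\mu\cdot 2^{-\lambda^*}\leq\tau$. Since $\tau\geq 4D$, we have $\lambda^*\leq\lceil\log_2 n\rceil$. The sets $H_t$ and the scores $z_e$ do not depend on the levels. By Observation~\ref{obs:alive}, the expected number of edges of $H_t$ whose level is at least $\lambda^*$ is at most $\tau/2$. Thus, the probability that this number exceeds $\tau$ for some $t$ is at most $n^2\exp(-\tau/6)\leq n^{-3}$. If this does not happen, then $\lambda$ never exceeds $\lambda^*$.

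Clearly, $Z_0=Z$. Consider now $1\leq j\leq\lambda^*$. The minimality of $\lambda^*$ gives $2^{-j}>\tau/(8D\mu)$. By Lemma~\ref{lem:bounded}, $2^{-j}Z_j/8$ is a sum of independent random variables in $[0,1]$, and by Corollary~\ref{cor:Z} its mean is
\[
\frac{2^{-j}Z}{8}\geq\frac{\tau}{192D}\geq\frac{12\ln n}{\delta^2}\enspace.
\]
Hence, $\Pr[|Z_j-Z|>\delta Z]\leq 2n^{-4}$. There are at most $n$ values of $j$, so the total failure probability is at most $3n^{-3}\leq 1/n$.
\end{proof}

Corollary~\ref{cor:space} and the following corollary together prove Theorem~\ref{thm:algorithm}.

\begin{corollary}
With probability at least $1-1/n$, the output of Algorithm~\ref{alg:stream} is a $(\nicefrac{1}{2}-\eps)$-approximation of $\mu$.
\end{corollary}
\begin{proof}
Assume that the event of Lemma~\ref{lem:sampling} occurs. By Corollary~\ref{cor:Z}, the output is at most $W$, which is at most $\mu$ by Lemma~\ref{lem:W_upper}. By the same corollary and Lemma~\ref{lem:W_lower}, the output is at least
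\[
\Bigl(\frac{1-\delta}{1+\delta}\Bigr)^3\cdot\frac{\mu}{2+6\delta}\geq\frac{(1-6\delta)(1-3\delta)}{2}\cdot\mu\geq\Bigl(\frac{1}{2}-\eps\Bigr)\mu\enspace.\qedhere
\]
\end{proof}

\section{Inapproximability for Bounded Degree Graphs} \label{sec:hardness}

We now prove that the ratio of Theorem~\ref{thm:algorithm} is optimal.
\ThmHardness*

The proof has two ingredients. The first is the notion of a blueprint~\cite{AJX26a,AJX26b}. For positive integers $P$ and $C$, let $[C]=\{1,\dotsc,C\}$, and consider a bipartite graph that has a left vertex $\bL(x)$ and a right vertex $\bR(x)$ for every string $x\in[C]^P$. Every edge of this graph has a \emph{stage} in $[P]$. We write $x_{<p}$ for the first $p-1$ symbols of $x$, and $\circ$ for concatenation. The graph is a \emph{proper blueprint} if the following conditions hold.
\begin{itemize}
\item Its edges form a matching.
\item If $(\bL(x),\bR(y))$ is an edge of stage $p$, then for every $z\in[C]^{P-p+1}$ at least one of the vertices $\bL(x_{<p}\circ z)$ and $\bR(y_{<p}\circ z)$ is isolated.
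\end{itemize}
The \emph{value} of a blueprint is its number of edges divided by $C^P$.

\begin{theorem}[Assadi, Jiang and Xiang~\cite{AJX26b}] \label{thm:blueprint}
There is a sequence of proper blueprints whose values converge to $\nicefrac{2}{3}$.
\end{theorem}

The second ingredient is a communication problem. Let $A$ and $B$ be disjoint sets of equal size, and let $a,b$ be positive integers with $a+b\leq|A|$. Alice holds subsets $X\subseteq A$ and $Y\subseteq B$ of sizes $a$ and $b$, and Bob holds a perfect matching $\sigma$ between $A$ and $B$. The \emph{overlap} of $\sigma$ is the number of its edges that connect $X$ with $Y$. Every integer $0\leq k\leq\min\{a,b\}$ is a possible overlap, and we denote by $\cD_k$ the uniform distribution over the triples $(X,Y,\sigma)$ with overlap $k$. By symmetry, under $\cD_k$ the sets $X$ and $Y$ are uniform and independent, and given them $\sigma$ is uniform among the perfect matchings with overlap $k$. The next lemma is derived from the hardness of Boolean hidden matching in Appendix~\ref{app:overlap}.

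\begin{restatable}{lemma}{LemOverlap} \label{lem:overlap}
Let $0\leq k<k'\leq\min\{a,b\}$ be integers such that $k'-k$ is divisible by $4$. Consider a protocol with public randomness in which Alice sends one message of $c$ bits, and Bob then accepts or rejects. If its acceptance probabilities under $\cD_k$ and $\cD_{k'}$ differ by at least $\beta>0$, then $c=\Omega(\beta^2\sqrt{k'-k})$.
\end{restatable}

We can now describe the hard instances. The function $(2-2w)/(2-w)$ equals $\nicefrac{1}{2}$ at $w=\nicefrac{2}{3}$. Thus, Theorem~\ref{thm:blueprint} lets us fix a proper blueprint whose value $w>0$ satisfies $(2-2w)/(2-w)<\nicefrac{1}{2}+\eps$. Let $Q=C^P$, let $K=wQ$ be the number of edges of this blueprint, and let $\cS$ be the set of its isolated vertices. All these depend only on $\eps$. Since $|\cS|=2Q-2K$,
\begin{equation} \label{eq:gap}
\frac{|\cS|}{|\cS|+K}<\frac{1}{2}+\eps\enspace.
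\end{equation}
Denote the edges of the blueprint by $(\bL(x^j),\bR(y^j))$ for $1\leq j\leq K$, numbered so that their stages satisfy $p_1\leq\dots\leq p_K$. Let $\cA_j$ be the set of vertices $\bL(x)$ with $x_{<p_j}=x^j_{<p_j}$, and let $\cB_j$ be the set of vertices $\bR(y)$ with $y_{<p_j}=y^j_{<p_j}$. Then $|\cA_j|=|\cB_j|$, and the second condition of a proper blueprint gives
\begin{equation} \label{eq:ban}
|\cA_j\setminus\cS|+|\cB_j\setminus\cS|\leq|\cA_j|\enspace.
\end{equation}
Both terms on the left are positive because of the edge $(\bL(x^j),\bR(y^j))$, and hence $|\cA_j|\geq 2$.

Let $N=\lfloor n/(4QK)\rfloor$, and assume that $n$ is large. Take two sets $U_L$ and $U_R$ of $QN$ vertices each. Choose uniformly at random a map $\theta$ that sends $U_L$ to the left vertices of the blueprint and $U_R$ to its right vertices, such that every vertex of the blueprint has exactly $N$ preimages. We call $\theta(u)$ the \emph{type} of $u$, and define $S=\theta^{-1}(\cS)$, $A_j=\theta^{-1}(\cA_j)$ and $B_j=\theta^{-1}(\cB_j)$.

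The stream begins with a \emph{pendant} edge $(u,u')$ for every $u\in S$, where $u'$ is a private copy of $u$. It continues with $K$ \emph{batches}, in the order $K,K-1,\dotsc,1$, where batch $j$ is a random perfect matching between $A_j$ and $B_j$. The pendant edges, and the edges of each batch, are listed in lexicographic order. Given $\theta$, the batches are independent, and each is of one of the following three kinds.
\begin{itemize}
\item A \emph{plain} batch is a uniformly random perfect matching.
\item For a \emph{high} batch, let $X_j=\theta^{-1}(\bL(x^j))$ and $Y_j=\theta^{-1}(\bR(y^j))$. Draw a number $k_0$ that is distributed as the overlap of a uniformly random perfect matching with respect to these sets. Let $k$ be the integer in $\{N-3,\dotsc,N\}$ that is congruent to $k_0$ modulo $4$. The batch is uniform among the perfect matchings with overlap $k$.
\item A \emph{low} batch is defined in the same way, but with $X_j=A_j\setminus S$ and $Y_j=B_j\setminus S$, and with $k$ being the integer in $\{0,\dotsc,3\}$ that is congruent to $k_0$.
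\end{itemize}
In the last two cases $|X_j|,|Y_j|\geq N$, and $|X_j|+|Y_j|\leq|A_j|$ by Inequality~\eqref{eq:ban}. Thus, the required matchings exist. The number $k_0$ is there only to meet the divisibility condition of Lemma~\ref{lem:overlap}, and its distribution does not depend on $\theta$.

Different batches might contain the same edge, so we make one last change. Every vertex $u$ is replaced by $K$ vertices $u_i$, where $i\in\mathbb{Z}_K$. An edge $(u,v)\in U_L\times U_R$ of batch $j$ is replaced by the $K$ edges $(u_i,v_{i+j})$, and a pendant edge $(u,u')$ is replaced by the $K$ edges $(u_i,u'_i)$. The result is a simple bipartite graph of maximum degree at most $\Delta=K+1$. It has at most $4QKN\leq n$ vertices, and we pad it with isolated vertices.

\begin{observation} \label{obs:sizes}
If all the batches are high, then $\mu\geq\mu_+=K\bigl((|\cS|+K)N-3K\bigr)$. If all the batches are low, then $\mu\leq\mu_-=K(|\cS|N+3K)$.
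\end{observation}
\begin{proof}
Consider the graph before the last change. If all the batches are high, take the $|\cS|N$ pendant edges and, from each batch $j$, the at least $N-3$ edges between $X_j$ and $Y_j$. These form a matching because the edges of the blueprint form a matching that avoids $\cS$. If all the batches are low, then $S$ covers the pendant edges and all but at most $3$ edges of each batch, so there is a vertex cover of size at most $|\cS|N+3K$. The last change turns a matching into a matching that is $K$ times larger, and does the same to a vertex cover.
\end{proof}

Fix an algorithm as in Theorem~\ref{thm:hardness} that uses $c$ bits, and say that it \emph{accepts} if its output exceeds $\mu_-$. By Inequality~\eqref{eq:gap}, $\mu_-<(\nicefrac{1}{2}+\eps)\mu_+$ for large $n$. Hence, the algorithm accepts with probability at least $\nicefrac{2}{3}$ when all the batches are high, and with probability at most $\nicefrac{1}{3}$ when they are all low.

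For $0\leq j\leq K$, let $\cH^{\mathrm{high}}_j$ be the distribution of the stream when batches $1,\dotsc,j$ are plain and the other batches are high. Define $\cH^{\mathrm{low}}_j$ analogously. Since $\cH^{\mathrm{high}}_K=\cH^{\mathrm{low}}_K$, we get the following observation.

\begin{observation} \label{obs:hybrid}
There are a kind $\kappa\in\{\mathrm{high},\mathrm{low}\}$ and an index $1\leq j\leq K$ such that the acceptance probabilities under $\cH^\kappa_{j-1}$ and $\cH^\kappa_j$ differ by at least $1/(6K)$.
\end{observation}

Fix such $\kappa$ and $j$, and let $X_j$ and $Y_j$ be the sets used by a batch of kind $\kappa$. The two distributions differ only in batch $j$. The point of the construction is that the batches arriving after it are plain, and so they can be generated without knowing $X_j$ and $Y_j$.

\begin{lemma} \label{lem:simulation}
Let $a=|X_j|$, $b=|Y_j|$ and $|A|=|A_j|$. There is a protocol with public randomness and one message of $c$ bits such that, for every $0\leq k\leq\min\{a,b\}$, its acceptance probability under $\cD_k$ equals the acceptance probability of the algorithm under $\cH^\kappa_j$, conditioned on batch $j$ having overlap $k$.
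\end{lemma}
\begin{proof}
Let $\pi$ be the map that gives the first $p_j-1$ symbols of the type of every vertex. The players sample $\pi$ publicly. For every $i\leq j$ we have $p_i\leq p_j$, so $\pi$ determines $A_i$ and $B_i$. In particular, the players can identify $A$ with $A_j$ and $B$ with $B_j$.

Given $\pi$, the distribution of $\theta$ is invariant under permutations of $A_j$ and under permutations of $B_j$, because $\pi$ is constant on each of these sets. Thus, $X_j$ and $Y_j$ are uniform and independent, exactly like the sets $X$ and $Y$ of Alice. She privately samples $\theta$ conditioned on $\pi$, $X_j=X$ and $Y_j=Y$. She then generates the pendant edges and batches $K,\dotsc,j+1$, feeds them to the algorithm, and sends its memory to Bob. Bob continues the execution with $\sigma$ as batch $j$, followed by plain batches $j-1,\dotsc,1$, which he generates from $\pi$. He accepts if the algorithm does.

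The map $\theta$ obtained in this way is uniformly distributed. Given $\theta$, the batches are independent, $\sigma$ is uniform among the perfect matchings with overlap $k$, and every other batch has the distribution prescribed by $\cH^\kappa_j$. This is the conditional distribution in the statement, since the overlap of a plain batch is independent of $\theta$.
\end{proof}

The next lemma completes the proof of Theorem~\ref{thm:hardness}.

\begin{lemma}
$c=\Omega(\sqrt{n})$, where the hidden constant depends only on $\eps$.
\end{lemma}
\begin{proof}
Let $\phi(k)$ be the acceptance probability of the protocol of Lemma~\ref{lem:simulation} under $\cD_k$, and let $k_0$ and $k$ be as in the definition of batch $j$ of kind $\kappa$. The algorithm accepts with probability $\mathbb{E}[\phi(k_0)]$ under $\cH^\kappa_j$, and with probability $\mathbb{E}[\phi(k)]$ under $\cH^\kappa_{j-1}$. By Observation~\ref{obs:hybrid},
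\begin{equation} \label{eq:advantage}
\mathbb{E}\bigl[|\phi(k)-\phi(k_0)|\bigr]\geq\frac{1}{6K}\enspace.
\end{equation}

The variable $k_0$ is hypergeometric with mean $ab/|A_j|$. This mean is $N/|\cA_j|\leq N/2$ in the high case, and is at least $N/Q$ in the low case. The variance of $k_0$ is at most its mean, and hence at most $QN$. By Chebyshev's inequality, $k_0$ is within $N/(4Q)$ of its mean except with probability $16Q^3/N$. When it is, $|k-k_0|\geq N/(4Q)-3$ in both cases.

For large $N$, Inequality~\eqref{eq:advantage} therefore implies that there is a value of $k_0$ for which both $|k-k_0|\geq N/(4Q)-3$ and $|\phi(k)-\phi(k_0)|\geq 1/(12K)$. As $k-k_0$ is divisible by $4$, Lemma~\ref{lem:overlap} gives $c=\Omega(K^{-2}\sqrt{N/Q})=\Omega(\sqrt{n})$.
\end{proof}

\appendix

\section{Hardness of Detecting the Overlap} \label{app:overlap}

This appendix supplies the proof that was deferred in Section~\ref{sec:hardness}.
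\LemOverlap*

In the \emph{Boolean hidden matching} problem of size $s$, Alice holds a string $x\in\{0,1\}^s$. Bob holds a perfect matching $M$ on $[s]$ and a bit $w_{ij}=w_{ji}$ for every $\{i,j\}\in M$. They are promised that there is a bit $\zeta$ such that $x_i\oplus x_j\oplus w_{ij}=\zeta$ for all $\{i,j\}\in M$, and Bob has to output $\zeta$. We use the following lower bound of Verbin and Yu~\cite{VY11}, which builds on Gavinsky et al.~\cite{GKKRW08}.

\begin{theorem} \label{thm:bhm}
If $s$ is divisible by $4$, then every one-way protocol with public randomness that solves Boolean hidden matching of size $s$ with probability at least $\nicefrac{2}{3}$ on every input sends $\Omega(\sqrt{s})$ bits.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
Let $s=k'-k$. Given an instance of Boolean hidden matching of size $s$, the players build a triple $(X,Y,\sigma)$ without communicating.

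They designate $2s$ elements $u_{i,h}$ of $A$ and $2s$ elements $v_{i,h}$ of $B$, where $i\in[s]$ and $h\in\{0,1\}$. For every $i$, Alice puts $u_{i,x_i}$ in $X$ and $v_{i,x_i}$ in $Y$. For every ordered pair $(i,j)$ with $\{i,j\}\in M$ and every bit $h$, Bob matches $u_{i,h}$ with $v_{j,h\oplus w_{ij}}$. Then $u_{i,x_i}$ is matched with $v_{j,x_j\oplus\zeta}$. Thus, the designated elements contribute $s$ to the overlap if $\zeta=0$, and nothing if $\zeta=1$.

The other elements are matched and assigned to $X$ and $Y$ in a fixed way. Of their edges, $k$ meet both $X$ and $Y$, $a-k'$ meet only $X$, $b-k'$ meet only $Y$, and $|A|-a-b+k$ meet neither. These four numbers are non-negative and their sum is $|A|-2s$, as required. The resulting triple has $|X|=a$ and $|Y|=b$, and its overlap is $k'$ if $\zeta=0$ and $k$ if $\zeta=1$.

Finally, the players apply independent and uniformly random public permutations to $A$ and to $B$. Any two triples with the same overlap are related by such a pair of permutations, since they have the same number of edges of each of the above four sorts. Hence, for every input, the permuted triple is distributed as $\cD_{k'}$ if $\zeta=0$, and as $\cD_k$ if $\zeta=1$.

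The given protocol now accepts with one of two fixed probabilities that differ by at least $\beta$, according to the value of $\zeta$. Repeating it $O(\beta^{-2})$ times with fresh randomness lets Bob find $\zeta$ with probability at least $\nicefrac{2}{3}$. By Theorem~\ref{thm:bhm}, $c\beta^{-2}=\Omega(\sqrt{s})$.
\end{proof}

\end{document}
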